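\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Biharmonic problems with arbitrary nonlinearity]{The critical dimension and exponent for stable solutions of biharmonic problems with arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the regularity thresholds for stable solutions of $\Delta^2u=f(u)$ when no sign, monotonicity or convexity condition is imposed on $f$. The critical dimension is $9$, not $12$, and for $n\geq10$ the critical growth exponent is
$$p_n=1+\frac{8}{n-6-2\sqrt{(n-1)/3}},$$
which is strictly smaller than the Joseph--Lundgren exponent. Below these thresholds we prove a priori estimates, in the interior and up to the boundary of any smooth bounded domain. Above them we construct singular stable solutions.
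\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the equation
\begin{equation}\label{eq}
\Delta^2u=f(u)\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $n\geq5$ and $f\in C^1(\R)$ is arbitrary. A solution is called stable if the quadratic form
$$\Lambda_u(\varphi):=\int_\Omega(\Delta\varphi)^2-\int_\Omega f'(u)\varphi^2$$
is nonnegative on $C_0^\infty(\Omega)$. We ask how much regularity follows from stability alone. Put
$$\beta_n=\min\Big\{n-4,\ 2+2\sqrt{\tfrac{n-1}{3}}\Big\},\qquad p_n=1+\frac{8}{n-4-\beta_n}.$$
Thus $\beta_n=n-4$ and $p_n=\infty$ exactly when $n\leq9$. For pointwise bounds we use the growth condition
\begin{equation}\label{G}
\begin{cases}
|f(t)|\leq Me^{|t|^\theta}\ \text{ with }0<\theta<2,&\text{if }n\leq9,\\
|f(t)|\leq M(1+|t|^p)\ \text{ with }1<p<p_n,&\text{if }n\geq10.
\end{cases}
\end{equation}

Our first result consists of interior estimates and a Liouville theorem.

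\begin{theorem}\label{th1}
Let $f\in C^1(\R)$, let $u\in C^4(\overline{B_1})$ be a stable solution of \eqref{eq} in $B_1$, and let $\|u\|_{H^2(B_1)}\leq K$.
\begin{enumerate}
\item For every $0<\beta<\beta_n$,
$$\int_{B_{1/2}}\Big(|D^2u|^2+\frac{|\nabla u|^2}{|x|^2}+\frac{u^2}{|x|^4}\Big)\frac{dx}{|x|^{\beta}}\leq C(n,\beta)K^2.$$
\item If $n\leq9$, then $[u]_{BMO(B_{1/2})}\leq C(n)K$. Hence $\|u\|_{L^q(B_{1/2})}\leq C(n,q)K$ for all $q<\infty$.
\item If \eqref{G} holds, then $\|u\|_{L^\infty(B_{1/2})}$ is bounded in terms of $n$, $K$ and the constants in \eqref{G}.
\end{enumerate}
Moreover, if $|f(t)|\leq M|t|^p$ with $1<p<p_n$, then zero is the only classical stable solution in $\R^n$ which is $O(|x|^{-4/(p-1)})$ at infinity.
\end{theorem}

The main point of the paper is that the dimension $9$ and the exponent $p_n$ are optimal.

\begin{theorem}\label{th2}
Let $n\geq10$, $p>p_n$ and $\gamma=\frac4{p-1}$.
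\begin{enumerate}
\item There is $f\in C^1(\R)$ with $|f(t)|\leq M|t|^p$ for which \eqref{eq} has a smooth radial stable solution in $\R^n$ comparable to $(1+|x|)^{-\gamma}$.
\item There is a smooth periodic function $\omega$ for which
$$\Delta^2u=\omega(\log u)\,u^p,\quad u>0\quad\text{in }\R^n$$
has a stable distributional solution $u_\infty\in H^3_{loc}(\R^n)$ comparable to $|x|^{-\gamma}$.
\item The function $u_\infty$ is the limit in $H^2_{loc}$ of smooth stable solutions $u_k$, whose nonlinearities satisfy $|f_k(t)|\leq M|t|^p$ with $M$ independent of $k$. There are a ball $B$ centered at $0$ and a constant $m$ such that, for all $k$, $u_k>m$ in $B$ and $u_k-m=|\nabla u_k|=0$ on $\partial B$.
\end{enumerate}
\end{theorem}

So in every dimension $n\geq10$, part (1) of Theorem \ref{th1} is false for $\beta>\beta_n$, part (2) is false, and part (3) and the Liouville theorem are false for $p>p_n$.

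It is useful to compare this with the equation $-\Delta u=f(u)$. For pure powers, Farina \cite{F} showed that the threshold is the Joseph--Lundgren exponent. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that stable solutions are bounded when $n\leq9$ and $f\geq0$, and obtained Morrey estimates in higher dimensions; see also \cite{PZZ}. Huang, Zhou and Zou \cite{HZZ} recently removed the sign condition. The thresholds in these works are those of $e^u$ and $u^p$. In the second order case, then, no nonlinearity is worse than the model ones.

The fourth order model problems are also well understood. For $\Delta^2u=u^p$, the Liouville theorem of Wei and Ye \cite{WY} was extended by Wei, Xu and Yang \cite{WXY} and by Hajlaoui, Harrabi and Ye \cite{HHY}. D\'avila, Dupaigne, Wang and Wei \cite{DDWW} reached the fourth order Joseph--Lundgren exponent $p_{JL}$, which is infinite for $n\leq12$. For $e^u$ the critical dimension is again $12$ \cite{DDGM,DGGW}. Extremal solutions for general convex increasing $f$ were treated in low dimensions in \cite{CEG,A}. The work closest to Theorem \ref{th1} is that of Warnault \cite{W1,W2} on radial solutions. For general $f$, he proved the regularity of the extremal solution in the ball when $n\leq9$, and Liouville theorems under decay conditions.

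The second order theory suggests that $12$ and $p_{JL}$ should be the thresholds for every $f$. Theorem \ref{th2} shows that this is false in every dimension $n\geq10$, since $p_n<p_{JL}$ (see the appendix). For example, $p_{10}=9+4\sqrt3$ and $p_{13}=11/3$, while the corresponding values of $p_{JL}$ are $\infty$ and about $28$.

To prove Theorem \ref{th1} we test stability with $|x|^{-\beta/2}\,x\cdot\nabla u$, as in \cite{CC,CFRS}. This gives a quadratic inequality in which $f$ does not appear, and we diagonalize it in Emden--Fowler coordinates. At frequency zero it produces the Joseph--Lundgren condition. However, it first loses its sign at \emph{infinite} radial frequency, and this is where $p_n$ comes from.

The solutions in Theorem \ref{th2} therefore oscillate rapidly. They are close to cubic splines in $\log|x|$, and narrow spikes of $f$ hold their local extrema at prescribed heights. Heuristically, an oscillation of fixed shape with phase $\Phi$ has energy density comparable to $|\nabla\Phi|^4$. The numbers $9$ and $\sqrt{(n-1)/3}$ do indeed appear in the theory of the $4$-Laplacian \cite{CCS}. We do not use this analogy in the proofs.

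The proof of Theorem \ref{th1} needs no maximum principle, and it extends to the boundary. Consider \eqref{eq} with one of the conditions
\begin{equation}\label{bc}
u=|\nabla u|=0\ \text{ on }\partial\Omega,\qquad\text{or}\qquad u=\Delta u=0\ \text{ on }\partial\Omega .
\end{equation}
Stability now means that $\Lambda_u\geq0$ on $H_0^2(\Omega)$ in the first case and on $H^2(\Omega)\cap H_0^1(\Omega)$ in the second. See \cite{CG} for earlier results on general domains.

\begin{theorem}\label{th3}
Let $\Omega$ be any smooth bounded domain, let $f\in C^1(\R)$ satisfy \eqref{G}, and let $u\in C^4(\overline\Omega)$ be a stable solution of \eqref{eq}, \eqref{bc} with $\|u\|_{H^2(\Omega)}\leq K$. Then $\|u\|_{L^\infty(\Omega)}$ is bounded in terms of $\Omega$, $K$ and the constants in \eqref{G}. If also $t^2f'(t)\geq(1+\varepsilon)tf(t)-M$ on $\R$ for some $\varepsilon>0$, one can take $K=K(\Omega,M,\varepsilon)$.
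\end{theorem}

By Theorem \ref{th2}(3), the first assertion is false for the Dirichlet problem in a ball when $n\geq10$ and $p>p_n$. We do not decide the borderline case $p=p_n$, nor whether \eqref{G} can be dropped from the $L^\infty$ bounds when $n\leq9$. The nonlinearities in Theorem \ref{th2} change sign, so they give no counterexample among positive increasing functions.

Sections 2, 3 and 4 contain the proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}. Two polynomial inequalities are left to the appendix.

\section{Proof of Theorem \ref{th1}}
We work in a setting which also covers a flattened boundary. Let $U$ be $B_1$ or $B_1\cap\{x_n>0\}$. In the second case we fix one of the conditions $\varphi=|\nabla\varphi|=0$ or $\varphi=0$ on $\{x_n=0\}$. A function $\varphi\in C^2(\overline U)$ is \emph{admissible} if it satisfies this condition and vanishes near $\partial B_1$.

Let $L=\partial_i(g^{ij}\partial_j)$, where $g$ is a smooth positive symmetric matrix with $g(0)=I$. We assume that $u\in C^4(\overline U)$ satisfies the condition on $\{x_n=0\}$, that $\|u\|_{H^2(U)}\leq K$, and that
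\begin{equation}\label{weak}
\int_ULu\,L\varphi=\int_Uf(u)\varphi,\qquad\int_U(L\varphi)^2\geq\int_Uf'(u)\varphi^2
\end{equation}
for all admissible $\varphi$. In the next three lemmas, constants depend only on $n$, $\|g\|_{C^3}$ and the exponent of the weight.

Let $X=x\cdot\nabla$. This field is tangent to $\{x_n=0\}$ and preserves both boundary conditions. The commutators
$$L_1=[L,X]=\partial_i\big((2g^{ij}-Xg^{ij})\partial_j\big),\qquad L_2=[L_1,X]$$
have order two. They equal $2\Delta$ and $4\Delta$ when $g\equiv I$. Given a function $\phi$, write $w=Xu$, $\Gamma=g^{ij}\phi_i\phi_j$ and
\begin{align*}
b_{g,\phi}[u]={}&([L,\phi]w)^2+2g^{ij}w_i(\Gamma w)_j-\operatorname{div}(x\phi^2)\,Lu\,L_1u\\
&+\phi^2\big((L_1u)^2+Lu\,L_2u\big)+L_1u\,[L,\phi^2]w+Lu\,[L_1,\phi^2]w .
\end{align*}
This is a quadratic form in $\nabla u$ and $D^2u$. Put $e[u]=|D^2u|^2+|x|^{-2}|\nabla u|^2$. If $|D^j\phi|\leq C|x|^{-a-j}$ for $j\leq2$, then
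\begin{equation}\label{bb}
|b_{g,\phi}[u]|\leq C|x|^{-2a}e[u],\qquad|b_{g,\phi}[u]-b_{I,\phi}[u]|\leq C|x|^{1-2a}e[u].
\end{equation}

\begin{lemma}\label{l21}
For every $\phi\in C_0^\infty(B_1)$ we have $\int_Ub_{g,\phi}[u]\geq0$.
\end{lemma}

\begin{proof}
Let $F=f(u)$ and $\psi=w\phi^2$. The function $(X+n)\psi$ is admissible, and integration by parts along $X$ gives no boundary term. Hence
\begin{align*}
\int\psi\,XF&=-\int Lu\,L(X+n)\psi=\int XLu\,L\psi-\int Lu\,L_1\psi\\
&=\int Lw\,L\psi-\int(L_1u\,L\psi+Lu\,L_1\psi).
\end{align*}
We also have the pointwise identities
\begin{gather*}
(L(w\phi))^2-Lw\,L\psi=([L,\phi]w)^2-2\Gamma wLw,\\
L\psi=\phi^2(XLu+L_1u)+[L,\phi^2]w,\qquad L_1\psi=\phi^2(XL_1u+L_2u)+[L_1,\phi^2]w.
\end{gather*}
Third derivatives of $u$ remain only in $-2\Gamma wLw$ and $\phi^2X(Lu\,L_1u)$. We integrate these terms by parts, using $w=0$ on the flat boundary, and obtain
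\begin{equation}\label{id}
\int(L(w\phi))^2-\int\phi^2w\,XF=\int b_{g,\phi}[u].
\end{equation}
Since $XF=f'(u)w$, the left hand side is nonnegative by \eqref{weak}.
\end{proof}

The next lemma says that, for a power weight, the same form is negative on all functions. Write $b_a=b_{I,|x|^{-a}}$.

\begin{lemma}\label{l22}
Let $v\in C^{1,1}(\R^n)$ have compact support. If $0<2a<\beta_n$, then
$$-\int_{\R^n}b_a[v]\geq c\int_{\R^n}|x|^{-2a}\big(e[v]+|x|^{-4}v^2\big).$$
If $n\leq9$ and $2a=n-4$, then
$$-\int_{\R^n}b_a[v]\geq c\int_{\R^n}|x|^{-n}\big((Xv)^2+|x|^2|\nabla Xv|^2\big).$$
\end{lemma}

\begin{proof}
Since $2a\leq n-4$, a logarithmic cut-off at the origin followed by mollification approximates $v$ in the norm $(\int|x|^{-2a}e[v])^{1/2}$. By \eqref{bb} and Fatou's lemma, we may assume that $v\in C_0^\infty(\R^n\setminus\{0\})$. The computation leading to \eqref{id} applies to $v$ with $F=\Delta^2v$, so
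$$-\int b_a[v]=\int|x|^{-2a}Xv\,X\Delta^2v-\int\big(\Delta(|x|^{-a}Xv)\big)^2.$$

Let $r=|x|$ and $\gamma=\frac{n-4}2-a\geq0$. Expand $v=r^{-\gamma}\sum_Yz_Y(\log r)Y$ in orthonormal spherical harmonics. If $Y$ has degree $\ell$, then $\Delta(r^sY)=(s-\ell)(s+\ell+n-2)r^{s-2}Y$. Set
$$\nu=\ell+\tfrac n2-1,\qquad s=-\gamma+i\tau,\qquad R(\xi)=\big(\xi^2-(\nu+1)^2\big)\big(\xi^2-(\nu-1)^2\big).$$
Then $\Delta^2(r^sY)=R(a+i\tau)r^{s-4}Y$, and Plancherel's theorem gives
$$-\int b_a[v]=\sum_Y\int_\R D\,|\hat z_Y(\tau)|^2d\tau,\qquad D=\operatorname{Re}\big(\bar s(s-4)R(a+i\tau)\big)-|s|^2R(i\tau).$$
Here
\begin{align*}
\operatorname{Re}R(a+i\tau)&=R(i\tau)+a^2(a^2-6\tau^2-2\nu^2-2),\\
\operatorname{Im}R(a+i\tau)&=4a\tau(a^2-\tau^2-\nu^2-1).
\end{align*}
Therefore $D=D_4\tau^4+D_2\tau^2+D_0$, with
\begin{equation}\label{D}
\begin{aligned}
D_4&=2(8a+2\gamma-3a^2)=2(n-1)-6(a-1)^2,\\
D_2&=(\nu^2+1)(16a+8\gamma-2a^2)-a^2(16a+24\gamma+6\gamma^2-a^2),\\
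D_0&=4\gamma R(a)-\gamma^2a^2(2\nu^2+2-a^2).
\end{aligned}
\end{equation}
In both cases of the lemma $|a-1|<\sqrt{(n-1)/3}$, so $D_4>0$. By Lemma \ref{lA}, $D\geq c(\tau^2+\nu^2)^2$ when $\gamma>0$, and $D\geq c\tau^2(\tau^2+\nu^2)$ when $\gamma=0$. Thus $-\int b_a[v]$ controls the squared $H^2$ norm of $r^\gamma v$, respectively the squared $H^1$ norm of $Xv$, on the cylinder $\R\times S^{n-1}$. These are the stated inequalities.
\end{proof}

\begin{lemma}\label{l23}
For $0<\beta<\beta_n$,
\begin{equation}\label{m1}
\int_{U\cap B_{1/2}}|x|^{-\beta}\big(e[u]+|x|^{-4}u^2\big)\leq CK^2.
\end{equation}
If $n\leq9$, then also
\begin{gather}
\int_{U\cap B_{1/2}}|x|^{-n}\big((Xu)^2+|x|^2|\nabla Xu|^2\big)\leq CK^2,\label{m2}\\
\int_{U\cap B_r}u^2\leq CK^2r^n\log\frac1r\qquad\text{for }r\leq\tfrac14.\label{m3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta\in C_0^\infty(B_1)$ be radial and equal to $1$ on $B_{1/2}$. Let $0<2a\leq n-4$, so that $|x|^{-2a}e[u]$ is integrable. Apply Lemma \ref{l21} with $\phi=|x|^{-a}\zeta(x)(1-\zeta(x/\epsilon))$ and let $\epsilon\to0$. By \eqref{bb} and dominated convergence, the lemma holds for $\phi=|x|^{-a}\zeta$.

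Let $v=\zeta u$. If $U$ is a half ball, extend $v$ to $\{x_n<0\}$ by zero for the first boundary condition, and by odd reflection for the second. Then $v\in C^{1,1}(\R^n)$, and $b_a[v]=b_{I,\phi}[u]$ in $U\cap B_{1/2}$. The integrals outside $B_{1/2}$ are bounded by $CK^2$. Hence \eqref{bb} gives
\begin{equation}\label{err}
-\int_{\R^n}b_a[v]\leq CK^2+C\int_{U\cap B_{1/2}}|x|^{1-2a}e[u].
\end{equation}
Take $2a=\beta$ and use Lemma \ref{l22}. The part of the last integral over a small fixed ball is absorbed by the left hand side, and the rest is at most $CK^2$. This proves \eqref{m1}. For $n\leq9$, take $2a=n-4$. The last integral in \eqref{err} is then controlled by \eqref{m1}, and \eqref{m2} follows.

Finally, let $N(r)$ be the $L^2$ norm of $u(r\,\cdot)$ on the unit sphere or half sphere. There is $r_0\in[\frac14,\frac12]$ with $N(r_0)\leq CK$. By \eqref{m2} and the Cauchy--Schwarz inequality, $N(r)\leq N(r_0)+CK\sqrt{\log(r_0/r)}$ for $r\leq r_0$. This gives \eqref{m3}.
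\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Part (1) is \eqref{m1}. Since $f$ is arbitrary, Lemma \ref{l23} can be translated and rescaled. We use it in the balls $B_{1/4}(z)$ with $z\in B_{3/4}$.

For (2) we compare different centers, an idea used in \cite{PZZ,HZZ}. Let $w_z(x)=(x-z)\cdot\nabla u(x)$. By \eqref{m2}, $\int_{B_{2r}(z)}w_z^2\leq CK^2r^n$ for $r\leq\frac1{16}$. Since $r\partial_iu=w_z-w_{z+re_i}$, we get $\int_{B_r(z)}|\nabla u|^2\leq CK^2r^{n-2}$ for $z\in B_{1/2}$. The Poincar\'e and John--Nirenberg inequalities give (2).

For (3) we use a doubling argument, as in \cite{PQS}. Define
\begin{align*}
\Psi(r)&=\log(1/r),&\rho(T)&=e^{-T^\theta}&&\text{if }n\leq9,\\
\Psi(r)&=r^{\beta+4-n},&\rho(T)&=T^{-(p-1)/4}&&\text{if }n\geq10,
\end{align*}
where $\beta\in(0,\beta_n)$ is chosen with $(n-4-\beta)(p-1)<8$. In both cases $\Psi(\rho(T))=o(T^2)$ as $T\to\infty$. By Lemma \ref{l23}, for small $r$,
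\begin{equation}\label{mean}
r^{-n}\int_{B_r(z)}u^2\leq CK^2\Psi(r).
\end{equation}
Suppose that $T=|u(z)|$ is large and that $|u|\leq2T$ in $B_{\rho(T)}(z)$. The function $\tilde u(x)=u(z+\rho(T)x)/T$ satisfies $|\tilde u(0)|=1$ and, by \eqref{G}, $|\tilde u|+|\Delta^2\tilde u|\leq C$ in $B_1$. Interior estimates give $|\nabla\tilde u|\leq C$ in $B_{1/2}$, so $\int_{B_1}\tilde u^2\geq c$. Then \eqref{mean} yields $cT^2\leq CK^2\Psi(\rho(T))$, which bounds $T$.

Thus there is $T_0$, depending only on the data, with the following property: if $z\in B_{3/4}$ and $T=|u(z)|\geq T_0$, then $|u|>2T$ somewhere in $B_{\rho(T)}(z)$. Increase $T_0$ so that $\sum_{k\geq0}\rho(2^kT_0)<\frac14$. If $|u|\geq T_0$ at a point of $B_{1/2}$, iteration shows that $u$ is unbounded in $B_{3/4}$. This is impossible, and (3) follows.

For the last assertion, put $\alpha=\frac4{p-1}$. Since $p\alpha=\alpha+4$, interior estimates give $|D^ju|\leq C(1+|x|)^{-\alpha-j}$ for $j\leq2$. Choose $\beta$ with $\max\{n-4-2\alpha,0\}<\beta<\beta_n$. Part (1), rescaled to $B_r$ with $r\geq1$, gives
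$$\int_{B_{r/2}}|x|^{-\beta-4}u^2\leq Cr^{-\beta}\int_{B_r}(1+|x|)^{-2\alpha-4}.$$
The right hand side tends to $0$ as $r\to\infty$, so $u\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{th2}}
Fix $n\geq10$, $p>p_n$ and $\gamma=\frac4{p-1}$. The condition on $p$ means that
\begin{equation}\label{sig}
\sigma:=\frac{n-6}2-\gamma>\sqrt{\frac{n-1}3}\geq\sqrt3 .
\end{equation}
For radial functions, in the variable $t=\log|x|$, equation \eqref{eq} reads
\begin{equation}\label{ode}
P(\partial_t)u=e^{4t}f(u),\qquad P(\xi)=\xi(\xi-2)(\xi+n-2)(\xi+n-4).
\end{equation}
We use two small parameters $h,\delta>0$ and the fast variable $s=t/h$. Let $P_h=h^4P(h^{-1}\partial_s)$. This operator is $\partial_s^4$ plus lower order terms with coefficients $O(h)$. Unless stated otherwise, limits and the symbol $o(1)$ refer to $(h,\delta)\to(0,0)$, and constants do not depend on $h$ or $\delta$.

\subsection{Construction of the solution}
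Our model is the $C^2$ cubic spline $S$ given by $S(0)=0$ and
$$S'(s)=\begin{cases}s,&s\leq0,\\ s(1-s),&0\leq s\leq1,\\ -\frac12(s-1)(3-s),&1\leq s\leq3,\end{cases}\qquad S'(s+3)=S'(s)\ \text{ for }s\geq0.$$
Then $S(1)=\frac16$, and $S(s+3)=S(s)-\frac12$ for $s\geq0$. The knots of $S$ form the set $\mathcal K=\{0,1,3,4,6,7,\dots\}$. They are exactly the zeros of $S'$, and $|S''|=1$ there. The two properties responsible for stability are
\begin{equation}\label{S}
(S'')^2-2S'S'''\equiv1,\qquad\frac13\int_0^3(S'')^2\,ds=\frac13 .
\end{equation}

Since $S$ is not monotone, we must arrange that all points at the same height see the same nonlinearity. The next lemma does this for one fold of the graph. Let $J=[-\frac54,\frac94]$, $S_0=S$ and $S_1(s)=S(s+3)+\frac12$. Note that $S_0=S_1$ for $s\geq0$.

\begin{lemma}\label{l31}
For $i=0,1$ and small $h,\delta$, there are $G_i\in C_0^\infty(\R)$ and $v_i\in C^\infty(J)$ with $P_hv_i=e^{4hs}G_i(v_i)$ and $v_i'(0)=0$, such that:
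\begin{enumerate}
\item $v_i\to S_i$ in $C^2(J)$ and in $C^3_{loc}(J\setminus\{0,1\})$, $|v_i'''|\leq C$, and $\|v_i''''\|_{L^2(J)}\leq C\delta^{-1/2}$;
\item for $k=0,1$, the function $G_i'(v_i(s))$ vanishes when $\frac18\leq|s-k|\leq\frac14$, and
$$\delta^2\int_{|s-k|<1/8}e^{4hs}G_i'(v_i)\,ds\to-1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $\chi\in C_0^\infty((0,1))$, the integrals $\int_\R\chi(\xi^2/2)\,d\xi$ and $\int_\R\chi'(\xi^2/2)\,d\xi$ are nonzero multiples of $\int\chi(x)x^{-1/2}dx$ and $\int\chi(x)x^{-3/2}dx$. They are therefore independent linear functionals. Choose $\chi_0$ for which they equal $-2-i$ and $-1$, and $\chi_1$ for which they equal $3$ and $1$. The numbers $-2-i$ and $3$ are the jumps of $S_i'''$ at $0$ and $1$.

Let $\bar v$ solve $P_h\bar v=0$ with the Cauchy data of $S$ at $s=\frac12$. It converges smoothly on compact sets to $s^2/2-s^3/3$. So it has a local minimum $m_0$ at a point $s_0\to0$ and a local maximum $m_1$ at a point $s_1\to1$, with $\bar v''(s_0)\to1$ and $\bar v''(s_1)\to-1$. Define
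$$G(m)=\frac1\delta\chi_0\Big(\frac{m-m_0}{\delta^2}\Big)+\frac1\delta\chi_1\Big(\frac{m_1-m}{\delta^2}\Big).$$
Let $v$ solve $P_hv=e^{4hs}G(v)$ on $[-\frac32,\frac52]$ with the same Cauchy data. On $[s_0+2\delta,s_1-2\delta]$ we have $m_0+\delta^2<\bar v<m_1-\delta^2$, so $v=\bar v$ there.

We follow $v$ to the right. Since $|G|\leq C/\delta$, on $[s_1-2\delta,s_1+2\delta]$ we have $|(v-\bar v)^{(j)}|\leq C\delta^{3-j}$ for $j\leq3$. In particular,
$$\delta^{-2}\big(m_1-v(s_1+\delta\xi)\big)\to\xi^2/2\quad\text{uniformly for }|\xi|\leq2.$$
By the choice of $\chi_1$, the increment of $v'''$ over this interval tends to $3$, and the integral of $\delta^2e^{4hs}G'(v)$ over it tends to $-1$. At $s_1+2\delta$ we have $v<m_1-\delta^2$ and $v'<0$, and the Cauchy data of $v$ tend to those of $S$ at $1+$.

The solution of the homogeneous equation with these data is $C^3$ close to $S|_{[1,3]}$. Its derivative is negative on $[s_1+2\delta,\frac52]$: near $1$ because it is concave, and elsewhere because $S'<0$. Hence $v$ coincides with it until $v$ reaches the level $m_0+\delta^2$. This happens near the zero of $S$ in $(\frac32,\frac74)$, where $S'\neq0$. Over an interval of length $O(\delta^2)$, the right hand side of the equation changes the Cauchy data only by $O(\delta)$. So $v$ crosses $[m_0,m_0+\delta^2]$ within such an interval. After that, $v$ again solves the homogeneous equation, decreases, and stays $C^3$ close to $S$.

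The argument on the left is the same, with $\chi_0$ in place of $\chi_1$. There $v$ crosses $[m_1-\delta^2,m_1]$ near the point of $(-\frac34,-\frac12)$ where $S_i=\frac16$. Finally, $G(v)$ vanishes outside a set of measure $O(\delta)$, which gives the bound on $v''''$. Thus $v$ satisfies (1) and (2). It has a critical point $s_*\to0$, and we take $v_i(s)=v(s+s_*)$ and $G_i=e^{4hs_*}G$.
\end{proof}

Put $\mu=e^{-3\gamma h}$, $\kappa=2(1-\mu)$ and
$$v_c(s)=\frac{(e^{2hs}-1)^2}{8h^2}=\frac{(|x|^2-1)^2}{8h^2}.$$
Then $v_c\to s^2/2$ smoothly on compact sets, and $v_c'<0$ for $s<0$. Consider the following functions of $s$:
\begin{gather*}
1+\kappa v_c\ \text{ on }(-\infty,-\tfrac34],\qquad1+\kappa v_0\ \text{ on }J,\\
\mu^j\big(1+\kappa v_1(s-3j)\big)\ \text{ on }J+3j,\quad j\geq1.
\end{gather*}
Consecutive domains overlap in $[-\frac54,-\frac34]+3j$, $j\geq0$. On the overlaps we interpolate, using translates of one fixed smooth cut-off. This defines a smooth positive radial function $u=1+\kappa v$ on $\R^n$, which is a polynomial near the origin. It satisfies
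\begin{equation}\label{ss}
u(e^{3h}x)=\mu\,u(x)\qquad\text{for }|x|\geq e^{9h/4}.
\end{equation}
Since $\mu(1+\kappa m)=1+\kappa(\mu m-\frac12)$, Lemma \ref{l31} gives
\begin{equation}\label{conv}
v\to S\ \text{ in }C^2_{loc}(\R)\text{ and in }C^3_{loc}(\R\setminus\mathcal K),
\end{equation}
with $v'''$ uniformly bounded on compact sets. By \eqref{ss} and \eqref{conv}, $v'$ has one simple zero near each $k\in\mathcal K$, and no other zero.

\begin{lemma}\label{l32}
For small $h,\delta$ there is $f\in C^1(\R)$, smooth on $(0,\infty)$, such that $\Delta^2u=f(u)$ in $\R^n$. It satisfies $f(\mu m)=\mu^pf(m)$ for small $m>0$, and $|f(m)|+|mf'(m)|\leq M|m|^p$ on $\R$ with $M=M(h,\delta)$.
\end{lemma}

\begin{proof}
Regard $u$ as a function of $s$. For $j\geq0$ let
$$I_j=\big\{\mu^j(1+\kappa m):\ -\tfrac1{25}<m<\tfrac16+\tfrac1{25}\big\}.$$
The function $u$ decreases except between its critical points near $3j$ and $3j+1$, where its values fill a compact interval $I_j'\subset I_j$. We have $S_i(-\frac34)\geq\frac16+\frac{17}{384}$, $S_i(\frac74)=-\frac{17}{384}$ and $\frac{17}{384}>\frac1{25}$. Hence
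$$u(3j-\tfrac34)>\sup I_j>\inf I_j>u(3j+\tfrac74)>u(3j+\tfrac94).$$
So the $I_j$ are disjoint, and values in $I_j$ are taken only for $s\in[-\frac34,\frac74]+3j$. No interpolation takes place there, and \eqref{ode} holds with
\begin{equation}\label{f}
f(m)=\mu^{jp}\kappa h^{-4}G_i\Big(\frac{\mu^{-j}m-1}\kappa\Big),\qquad m\in I_j,\quad i=\min\{j,1\}.
\end{equation}
Every value in $(0,\sup u)\setminus\bigcup I_j'$ is taken exactly once, with nonzero derivative. Thus $f(u)=\Delta^2u$ defines a smooth function on $(0,\sup u)$. It is constant near $\sup u$. We extend it by this constant to the right, and by zero to $(-\infty,0]$. The scaling law follows from \eqref{ss}, because $\mu e^{-12h}=\mu^p$. It implies the stated bounds, and also that $f$ is $C^1$ at $0$.
\end{proof}

\subsection{Stability}
Let $V(t)=e^{4t}f'(u)$. From now on, primes on $y$, $z$, $\eta$ and $\psi_k$ denote derivatives in $t$. Set
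$$Q(z)=\int_\R\big(z''^2+a_1z'^2+a_0z^2-Vz^2\big)\,dt,$$
where $a_1=\frac{n^2+(n-4)^2}4$ and $a_0=\frac{n^2(n-4)^2}{16}$. Write $\varphi\in C_0^\infty(\R^n\setminus\{0\})$ as $|x|^{-(n-4)/2}\sum_Yz_Y(t)Y$. As in Lemma \ref{l22}, the symbol of $\int(\Delta\varphi)^2$ is $R(i\tau)$. It is smallest for $\ell=0$, where it equals $\tau^4+a_1\tau^2+a_0$. Hence $\Lambda_u(\varphi)\geq\sum_YQ(z_Y)$. Such $\varphi$ are dense in $H^2(\R^n)$ and $f'(u)$ is bounded, so it suffices to prove that $Q\geq0$ on $C_0^\infty(\R)$.

Define
$$y(t)=h\,e^{(n-6)t/2}\,v'(t/h),$$
which is a constant multiple of $e^{(n-6)t/2}u_t$. Applying $\partial_t-4$ to \eqref{ode}, we find
\begin{equation}\label{y}
y''''-c_1y''+c_0y=Vy,\qquad c_1=\frac{n^2}2+2,\quad c_0=\Big(\frac{n^2}4-1\Big)^2.
\end{equation}
Note that $c_1-a_1=2(n-1)$. Let $\eta\in C_0^\infty(\R)$. Multiplying \eqref{y} by $y\eta^2$ and integrating by parts, we obtain $Q(y\eta)=\int_\R H[y,\eta]$, where
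\begin{equation}\label{H}
\begin{aligned}
H[y,\eta]&=y^2\eta''^2+q\,\eta'^2-2(n-1)\big((y\eta)'\big)^2-(c_0-a_0)y^2\eta^2,\\
q&=2y'^2-4yy''+c_1y^2 .
\end{aligned}
\end{equation}
Since $v'''$ is bounded and $S'$ vanishes at the knots, \eqref{conv} shows that $v'v'''\to S'S'''$ locally uniformly. Also $y(t+3h)=e^{3\sigma h}y(t)$ for $t\geq9h/4$, by \eqref{ss}. Together with \eqref{S}, this gives, uniformly for $t\geq-5h/4$,
\begin{equation}\label{as}
y=O(h)e^{\sigma t},\qquad y'=\big(S''(t/h)+o(1)\big)e^{\sigma t},\qquad q=(2+o(1))e^{2\sigma t}.
\end{equation}

We first treat test functions which vanish at the zeros of $y$.

\begin{lemma}\label{l33}
There is $c>0$ such that, for small $h,\delta$ and all $\eta\in C_0^\infty(\R)$,
$$Q(y\eta)\geq c\int_{-1}^\infty e^{2\sigma t}(\eta^2+\eta'^2)\,dt.$$
\end{lemma}

\begin{proof}
Consider first $t>0$. Let $E=\int_0^\infty e^{2\sigma t}\eta'^2$ and $N=\int_0^\infty e^{2\sigma t}\eta^2$. Expanding $\int_0^\infty e^{2\sigma t}(\eta'+\sigma\eta)^2\geq0$ gives Hardy's inequality
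\begin{equation}\label{hardy}
E\geq\sigma^2N+\sigma\eta(0)^2.
\end{equation}
By \eqref{S}, the function $s\mapsto\int_0^s((S'')^2-\frac13)$ is bounded on $[0,\infty)$. One integration by parts therefore gives
$$\int_0^\infty S''(t/h)^2e^{2\sigma t}\eta^2\,dt=\frac N3+O(h)E.$$
By \eqref{sig}, we can fix $\vartheta<1$ with $\vartheta\sigma^2\geq\frac{n-1}3$ and $\vartheta\sigma\geq\frac32$. Then \eqref{H}--\eqref{hardy} yield
\begin{equation}\label{out}
\int_0^\infty H[y,\eta]\geq(2-o(1))E-\frac{2(n-1)}3N\geq(2-2\vartheta-o(1))E+3\eta(0)^2.
\end{equation}

For $t<0$ we compare $y$ with
$$y_c=h\,e^{(n-6)t/2}v_c'(t/h)=e^{nt/2}\sinh t.$$
This function solves \eqref{y} with $V=0$, and $y_c(0)=0$, $y_c'(0)=1$, $y_c''(0)=n$. Put $z=y_c\eta$ and $Z=\int_{-\infty}^0(z''^2+a_1z'^2+a_0z^2)$. On the half line, the integrations by parts which gave \eqref{H} leave one boundary term:
$$\int_{-\infty}^0H[y_c,\eta]=Z-n\,\eta(0)^2.$$
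Since $z(0)=0$ and $z'(0)=\eta(0)$,
\begin{equation}\label{tr}
Z-(n-2)\eta(0)^2=\int_{-\infty}^0\Big(z''-(n-2)z'+\frac{n(n-4)}4z\Big)^2\geq0.
\end{equation}
Next, $\int_{-1}^0((t\eta)'')^2=\int_{-1}^0(t^2\eta''^2+2\eta'^2)+2\eta'(-1)^2$, and $t\eta=(t/y_c)z$ with $t/y_c$ smooth. With \eqref{tr}, this gives
\begin{equation}\label{core}
\int_{-1}^0(t^2\eta''^2+\eta'^2+\eta^2)\leq CZ.
\end{equation}

We have $y=y_c$ for $t\leq-5h/4$. On $[-\frac54,0]$ both $v''$ and $v_c''$ tend to $1$, and $v'(0)=v_c'(0)=0$. Hence $y/y_c\to1$ uniformly on $[-5h/4,0)$. By this and \eqref{as},
$$|H[y,\eta]-H[y_c,\eta]|\leq o(1)(t^2\eta''^2+\eta'^2+\eta^2)$$
on that interval. Using \eqref{core} and then \eqref{tr}, we obtain
\begin{equation}\label{in}
\int_{-\infty}^0H[y,\eta]\geq(1-o(1))Z-n\,\eta(0)^2\geq\Big(\frac1{n-2}-o(1)\Big)Z-3\eta(0)^2.
\end{equation}
Adding \eqref{out} and \eqref{in} gives $Q(y\eta)\geq c(E+Z)$. The lemma follows from \eqref{hardy} and \eqref{core}.
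\end{proof}

The remaining directions are controlled by the spikes of $f$.

\begin{lemma}\label{l34}
If $h$ is small, and $\delta$ is small depending on $h$, then $Q\geq0$ on $C_0^\infty(\R)$.
\end{lemma}

\begin{proof}
Fix $h$ so small that, for all small $\delta$, the preceding lemmas apply and the quantities in Lemma \ref{l31}(2) are at most $-\frac12$. For $k\in\mathcal K$, let $t_k$ be the zero of $y$ near $hk$. Let $\psi_k$ be translates of one cut-off, with $\psi_k=1$ for $|t-hk|\leq h/8$ and support in $J_k=\{|t-hk|<h/4\}$. The intervals $J_k$ are disjoint.

Let $k=3j$ or $k=3j+1$, and let $i=\min\{j,1\}$. By \eqref{f}, on $J_k$ we have $V=h^{-4}e^{4h\tilde s}G_i'(v_i(\tilde s))$ with $\tilde s=t/h-3j$. So Lemma \ref{l31}(2) gives
$$Q(\psi_k)\geq-\int V\psi_k^2\geq\tfrac12h^{-3}\delta^{-2}.$$

The zeros of $y$ are simple. Hence every $z\in C_0^\infty(\R)$ can be written as a finite sum
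$$z=y\eta+\sum_kz(t_k)\psi_k,\qquad\eta\in C_0^\infty(\R).$$
By \eqref{y}, the bilinear form associated with $Q$ satisfies
$$Q(y\eta,\psi_k)=\int\eta\Big(y\,(\psi_k''''-a_1\psi_k''+a_0\psi_k)+\psi_k(c_1y''-c_0y)\Big)+\int(\eta\psi_k)'y'''.$$
By Lemma \ref{l31}(1) and \eqref{ss}, $\|y\|_{H^3(J_k)}\leq C_h\delta^{-1/2}e^{\sigma hk}$, with $C_h$ independent of $k$ and $\delta$. Therefore
$$|Q(y\eta,\psi_k)|\leq C_h\delta^{-1/2}N_k,\qquad N_k^2:=\int_{J_k}e^{2\sigma t}(\eta^2+\eta'^2).$$
Combining these estimates with Lemma \ref{l33}, we get
$$Q(z)\geq\sum_k\Big(cN_k^2-2C_h\delta^{-1/2}N_k|z(t_k)|+\tfrac12h^{-3}\delta^{-2}z(t_k)^2\Big).$$
Every term is nonnegative once $2C_h^2h^3\delta\leq c$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Fix $h$ and $\delta$ as in Lemma \ref{l34}. Constants may now depend on them. The function $u$ is a stable solution, and by \eqref{ss} it is comparable to $(1+|x|)^{-\gamma}$. This proves (1).

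For $k\geq0$ let
$$u_k(x)=\mu^{-k}u(e^{3hk}x),\qquad f_k(m)=\mu^{-kp}f(\mu^km).$$
Then $u_k$ is a stable solution of $\Delta^2u_k=f_k(u_k)$, and $f_k$ satisfies the bounds of Lemma \ref{l32} with the same $M$. By \eqref{ss}, $|D^ju_k|\leq C_j|x|^{-\gamma-j}$, and on each compact subset of $\R^n\setminus\{0\}$ the sequence $u_k$ is eventually equal to a function $u_\infty$ comparable to $|x|^{-\gamma}$. Likewise, on each compact subset of $(0,\infty)$, $f_k(m)$ is eventually equal to $\omega(\log m)m^p$, where $\omega$ is smooth and has period $3\gamma h$.

Since $\gamma+3<n/2$, dominated convergence gives $u_k\to u_\infty$ in $H^3_{loc}$. We also have $|f_k(u_k)|\leq C|x|^{-\gamma-4}$ and $|f_k'(u_k)|\leq C|x|^{-4}$. Both bounds are locally integrable, so the equation and the stability inequality pass to the limit. This proves (2).

Finally, let $\partial B$ be the sphere on which $u$ has its local minimum near $s=3$, and let $m$ be the value of $u$ there. All the $u_k$ coincide with $u$ near $\partial B$. By the proof of Lemma \ref{l32}, the successive local minima of $u$ decrease, so $u_k>m$ in $B$. This proves (3). \qed

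\section{Proof of Theorem \ref{th3}}
Let $\Psi$, $\rho$ and $\beta$ be as in the proof of Theorem \ref{th1}(3). We claim that
\begin{equation}\label{glob}
r^{-n}\int_{\Omega\cap B_r(z)}u^2\leq CK^2\Psi(r)\qquad\text{for all }z\in\Omega\text{ and }r\leq r_0(\Omega).
\end{equation}
By the interior estimate, we may assume that $d=\operatorname{dist}(z,\partial\Omega)$ is small. Take a nearest boundary point as origin, so that $z=de_n$ and $\Omega$ is locally $\{x_n>\psi(x')\}$, with $\psi(0)=0$ and $\nabla\psi(0)=0$. The map $y=(x',x_n-\psi(x'))$ preserves volume and turns $\Delta$ into an operator $L$ as in Section 2. After a fixed dilation, \eqref{weak} holds for either of the conditions \eqref{bc}, and Lemma \ref{l23} applies. This proves \eqref{glob} for $r\geq d/8$, since then $B_r(z)\subset B_{9r}$.

Let $r<d/8$, and suppose first that $n\geq10$. Estimate \eqref{m1} at the boundary point gives
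$$\int_{B_{d/2}(z)}\big(|D^2u|^2+d^{-2}|\nabla u|^2+d^{-4}u^2\big)\leq CK^2d^\beta.$$
The interior form of \eqref{m1}, rescaled to $B_{d/2}(z)$, then gives \eqref{glob}.

Suppose now that $n\leq9$. For a point $\xi$ of the flat boundary near $0$, let $w_\xi=(y-\xi)\cdot\nabla_yu$. An affine change of variables preserving the half space sends $\xi$ to $0$ and $g(\xi)$ to $I$. So \eqref{m2} applies with center $\xi$, and
$$\int_{B_{3d}(\xi)\cap\{y_n>0\}}\big(w_\xi^2+d^2|\nabla w_\xi|^2\big)\leq CK^2d^n.$$
In the flat coordinates,
$$d\,\partial_iu=w_0-w_{de_i}\quad(i<n),\qquad y_n\partial_nu=w_0-\sum_{i<n}y_i\partial_iu.$$
The image of $B_{d/2}(z)$ lies in $\{|y|<2d,\ y_n>d/4\}$. It follows that
$$\int_{B_{d/2}(z)}\big(d^2|\nabla u|^2+d^4|D^2u|^2\big)\leq CK^2d^n.$$
Let $\bar u$ be the mean of $u$ over $B_{d/2}(z)$. The function $u-\bar u$ is a stable solution for a translate of $f$. By Poincar\'e's inequality and the rescaled interior form of \eqref{m3},
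$$\int_{B_r(z)}(u-\bar u)^2\leq CK^2r^n\log(d/r).$$
Estimate \eqref{m3} at the boundary point gives $\bar u^2\leq CK^2\log(1/d)$. This completes the proof of \eqref{glob}.

Choose $z$ with $|u(z)|=T:=\|u\|_{L^\infty(\Omega)}$, and suppose that $T$ is large. The function $\tilde u(x)=u(z+\rho(T)x)/T$ satisfies $|\tilde u|\leq1$, $|\Delta^2\tilde u|\leq C$ and \eqref{bc} in a dilated domain. The local $W^{4,q}$ estimates up to the boundary \cite{ADN}, with $q>n$, are uniform under this dilation and give $|\nabla\tilde u|\leq C$. Since $|\tilde u(0)|=1$ and $\tilde u$ vanishes on the boundary, $|\tilde u|\geq\frac12$ in a ball of fixed radius inside the domain. By \eqref{glob}, $cT^2\leq CK^2\Psi(\rho(T))$, which bounds $T$.

For the last assertion, we test the equation and the stability inequality with $u$:
$$\int_\Omega(\Delta u)^2\geq\int_\Omega f'(u)u^2\geq(1+\varepsilon)\int_\Omega(\Delta u)^2-M|\Omega|.$$
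Hence $\|u\|_{H^2(\Omega)}^2\leq C\|\Delta u\|_{L^2(\Omega)}^2\leq CM|\Omega|/\varepsilon$. \qed

\section{Appendix}
Here we check that the coefficients $D_2$ and $D_0$ in \eqref{D} have the right sign whenever $D_4$ does.

\begin{lemma}\label{lA}
Let $a>0$, $\gamma\geq0$ and $3a^2\leq8a+2\gamma$. Let $\nu=a+\gamma+1+\ell$ with $\ell\geq0$. There is $c=c(a,\gamma)>0$ such that $D_2\geq c\nu^2$ and, if $\gamma>0$, $D_0\geq c\nu^4$.
\end{lemma}

\begin{proof}
The coefficient $D_2$ is an affine function of $\nu^2$, with slope
$$16a+8\gamma-2a^2\geq\tfrac13(32a+20\gamma)>0.$$
So it suffices to show that $D_2>0$ when $\ell=0$. If $a\leq1$, we use $a^2\leq a$ and $\nu^2+1>2a+2\gamma+\gamma^2$ to get
$$D_2\geq14a(2a+2\gamma+\gamma^2)-a(16a+24\gamma+6\gamma^2)>0.$$
If $a\geq1$, then
\begin{align*}
3D_2&\geq(32a+20\gamma)\big((a+\gamma+1)^2+1\big)-(8a+2\gamma)(16a+24\gamma+6\gamma^2)\\
&=32a(a^2-2a+2)+4\gamma(21a^2-30a+10)+8\gamma^2(3a+\gamma-1)>0.
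\end{align*}

For $D_0$, put $k=\gamma+\ell$, so that $R(a)=k(2a+k)(k+2)(2a+k+2)$. We have $\gamma\leq k$ and $a^2\leq\frac43(2a+k)$. Therefore
\begin{align*}
D_0&\geq\tfrac43\gamma k(2a+k)\big[3(k+2)(2a+k+2)-(2\nu^2+2-a^2)\big]\\
&=\tfrac43\gamma k(2a+k)\big[k^2+2ak+8+(8a+8k-a^2)\big]\geq\tfrac43\gamma k^4 .
\end{align*}
If $\gamma>0$, then $k\geq c\nu$, and the lemma follows.
\end{proof}

Finally, let $n\geq10$, $2a=\beta_n$ and $\ell=0$. Then $\gamma=\frac4{p_n-1}$ and $D_4=0$, so the lemma applies. The inequality $D_0>0$ reads
$$p_n\,\gamma(\gamma+2)(n-2-\gamma)(n-4-\gamma)>\frac{n^2(n-4)^2}{16}.$$
For exponents above $\frac{n+4}{n-4}$, this is the inequality which defines the range $p<p_{JL}$ (see \cite{DDWW}). Thus $p_n<p_{JL}$ for every $n\geq10$.

\end{document}
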